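\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Weak H\"older continuity of the integrated density of states]{Weak H\"older continuity of the integrated density of states for the Anderson--Bernoulli model at all energies}
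\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on $\ZZ^d$, $d\ge2$.
The single site distribution is only required to have compact support and not to be a point mass, so Bernoulli potentials are included.
We prove that the density of states measure of an interval of length $\eps$ is at most $C\exp(-|\log\eps|^{\kappa})$, where $\kappa>0$ depends only on $d$.
This holds at every energy and every strength of the disorder, with or without localization.
The bound available so far in this generality was the estimate $C/|\log\eps|$ of Craig and Simon.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The integrated density of states (IDS) of a random Schr\"odinger operator counts its energy levels per unit volume.
Its modulus of continuity measures how often the operator is nearly resonant with a given energy, and it governs how well the IDS can be approximated.
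Gruber, Lenz and Veseli\'c \cite{GLV} proved $L^p$-convergence of the finite volume approximants for continuum operators of finite local complexity.
They singled out randomness of Bernoulli type as the case in which continuity results were missing.
On the lattice the approximants converge uniformly \cite{LMV}, but there too the regularity of the limit is poorly understood when the potential takes finitely many values.

The following is known about the density of states measure of an interval of length $\eps$.
\begin{itemize}
\item If the single site distribution has a bounded density, it is at most $C\eps$ \cite{Wegner}. The proof averages over one continuous random variable and gives nothing for distributions with atoms.
\item In dimension one the IDS is H\"older continuous also for Bernoulli potentials \cite{CKM}, with an exponent which is necessarily small at large disorder \cite{ST}. The proofs use transfer matrices.
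\item For every bounded ergodic potential on $\ZZ^d$ the measure is at most $C/|\log\eps|$ \cite{CS}. See \cite{BKlein} for the continuum in dimensions $d\le3$.
\item In regimes of localization, higher powers of the logarithm have been obtained: near the bottom of the spectrum in the continuum \cite{GK}, and on the lattice for potentials with many values at large disorder \cite{Imbrie}.
Localization for Bernoulli potentials near the spectral edge was proved in \cite{BKenig} for the continuum, and in \cite{DS,LZ,LLZ} for the lattice. The Wegner estimates in these papers are steps of a multiscale analysis and use decay of the Green function on smaller scales.
\end{itemize}
We know of no published improvement of the bound of \cite{CS} for Bernoulli potentials in dimension $d\ge2$ which is valid at all energies.
Our main result replaces $1/|\log\eps|$ by $\exp(-|\log\eps|^\kappa)$, a modulus known as weak H\"older continuity.
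It is smaller than every power of $1/|\log\eps|$.

The proof has two parts.
First we show that, with very high probability, a linear combination of two columns of the Green function is bounded below at almost all sites of a cube.
This is a quantitative counterpart of a theorem of Ganguly and Nachmias \cite{GN} on the exact zeros of Dirichlet eigenfunctions.
As in their work, one estimate bounds the edge boundary of the support and another excludes large islands of zeros.
The use of the Littlewood--Offord inequality along diagonals, combined with a dimension count, also appears there; diagonals were used for unique continuation earlier in \cite{DS}.

Secondly, we view the size of the diagonal of the Green function as a landscape in which a resonance is a hill.
We resample the potential in a cube at the foot of the hill.
This lowers the hill only slightly, but it leads to a much more probable configuration, from which the position of the cube can almost be recovered.
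Iteration shows that high hills are very rare. No decay of the Green function is needed.

Section~\ref{s:results} contains the model and the theorems.
The two parts of the proof occupy Sections~\ref{s:sources} and~\ref{s:resonances}.
Section~\ref{s:random} passes from two-valued potentials to general single site distributions.

\section{Model and results}\label{s:results}

Let $d\ge2$. We consider the operator
\[
(Hu)(x)=-\sum_{y\sim x}u(y)+V_x\,u(x)
\]
on $\ell^2(\ZZ^d)$, where $y\sim x$ means that $x$ and $y$ are nearest neighbours.
Except in Theorem~\ref{t:anderson} and its proof, the potential satisfies the following

\begin{ass}\label{a:two}
The random variables $V_x$, $x\in\ZZ^d$, are independent. There is $K\ge2$ such that each $V_x$ takes exactly two values $a_x,b_x\in[-K,K]$, each with probability at least $1/K$, and $|a_x-b_x|\ge1/K$.
\end{ass}

To \emph{flip} a site $x$ is to replace $V_x$ by its other value.
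For a finite set $\Lambda\subset\ZZ^d$ we write $\sharp\Lambda$ for its cardinality, $\partial\Lambda$ for the set of edges with exactly one end in $\Lambda$, and $H^\Lambda$ for the restriction of $H$ to $\ell^2(\Lambda)$. Put
\[
\kappa=\frac1{1500\,d}.
\]

\begin{thm}\label{t:main}
Under Assumption~\ref{a:two} there is a constant $C$, depending only on $d$ and $K$, such that for all finite $\Lambda\subset\ZZ^d$, all $E\in\RR$ and all $\eps\in(0,1)$ the interval $I=[E-\eps,E+\eps]$ satisfies
\[
\EE\Tr\chi_I(H^\Lambda)+\EE\Tr\big[\chi_\Lambda\,\chi_I(H)\big]
\le C\Big(e^{-|\log\eps|^\kappa}\,\sharp\Lambda+\sharp\partial\Lambda\Big).
\]
\end{thm}

If the $V_x$ are independent with common distribution $\mu$, the IDS is
$N_\mu(E)=\EE\langle\delta_0,\chi_{(-\infty,E]}(H)\delta_0\rangle$.

\begin{thm}\label{t:anderson}
Let $\mu$ be a compactly supported probability measure on $\RR$ which is not a point mass. There is $C=C(d,\mu)$ with the following properties.

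(a) For all $E,E'\in\RR$ with $0<|E-E'|<1$,
\[
|N_\mu(E)-N_\mu(E')|\le C\exp\big(-\big|\log|E-E'|\big|^{\kappa}\big).
\]

(b) If $\mu'$ is a compactly supported probability measure whose $L^1$-Wasserstein distance from $\mu$ is at most $\eps^2<1$, then
\[
\sup_E|N_\mu(E)-N_{\mu'}(E)|\le C\exp(-|\log\eps|^\kappa).
\]
\end{thm}

\begin{rem}
\begin{itemize}
\item The $V_x$ in Theorem~\ref{t:main} need not be identically distributed. Thus one may add any bounded deterministic potential, for instance one given by a colouring of $\ZZ^d$ as in \cite{GLV}. The boundary term disappears along van Hove sequences.
\item Part (b) improves the logarithmic dependence of the IDS on the single site distribution found in \cite{HM}.
\item We do not prove H\"older continuity, which would correspond to $\kappa=1$, and we have not optimized $\kappa$. The proof uses that $H$ is real symmetric and that a flip has rank one. It does not cover magnetic fields or the continuum.
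\end{itemize}
\end{rem}

Below, $c$ and $C$ denote positive constants depending only on $d$ and $K$.
Distances are taken in the maximum norm, $Q_n(w)=\{x\in\ZZ^d:|x-w|_\infty\le n\}$, and $Q_n=Q_n(0)$.
We fix an integer $r\ge r_0(d,K)$ and set
\begin{equation}\label{e:parameters}
R=r^3,\qquad s=R^{2d+4},\qquad \ell=s^3=r^{18d+36},\qquad g=\ell^{3/2}.
\end{equation}

\section{Lower bounds on solutions with two sources}\label{s:sources}

In this section $z\in\CC$ is fixed, with $|\re z|\le K+2d+1$ and $e^{-\ell^3}\le\im z\le1$.

\begin{dfn}\label{d:regular}
A site $w$ is \emph{$z$-regular} if every $v\in\ell^2(\ZZ^d)$ for which $(H-z)v$ is supported on at most two sites of $Q_{\ell+1}(w)$ satisfies
\[
\sharp\Big\{x\in Q_\ell(w):|v(x)|<e^{-\ell^2}\max_{Q_{2\ell}(w)}|v|\Big\}\le\frac{\sharp Q_\ell}{r}.
\]
\end{dfn}

\begin{thm}\label{t:regular}
Each site is $z$-regular with probability at least $1-e^{-\sqrt r}$.
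\end{thm}

We use two classical results.

\emph{Warren's theorem} \cite{Warren,PR}: $n$ real polynomials of degree at most two in $k$ variables realize at most $(Cn)^k$ sign patterns in $\{-,0,+\}^n$.

\emph{The Kolmogorov--Rogozin inequality} \cite{Rogozin}: suppose that each of $n$ independent real random variables takes two values at distance at least $\delta$, both with probability at least $1/K$. Then their sum lies in a given interval of length $\delta/2$ with probability at most $C/\sqrt n$.

We also use the familiar \emph{cone property} of the lattice. If $e$ is a unit lattice vector and $(H-z)v$ vanishes at $x+e$, then
\begin{equation}\label{e:cone}
|v(x)|\le C\max\big\{|v(y)|:\ y=x+e\text{ or }y\sim x+e,\ y\ne x\big\}.
\end{equation}

The first lemma says that a system of linear equations with few unknowns can be solved only for few potentials.

\begin{lem}\label{l:count}
Let $U\subset\ZZ^d$ be finite, let $f_x,g_x$, $x\in U$, be non-random linear forms on $\CC^k$, and let $\alpha>0$. Put $T(\xi)=\{x\in U:|g_x(\xi)|\ge\alpha\}$. The probability that there is $\xi\in\CC^k$ with $\sharp T(\xi)\ge m$ and
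\[
|V_xg_x(\xi)-f_x(\xi)|<\frac{\alpha}{2K}\quad\text{for all }x\in T(\xi)
\]
is at most $(C\sharp U)^{2k}e^{-m/K}$.
\end{lem}

\begin{proof}
The signs at $\xi$ of the polynomials $|g_x|^2-\alpha^2$ and $|a_xg_x-f_x|^2-|b_xg_x-f_x|^2$ determine $T(\xi)$. On the event in question they also determine $V$ on $T(\xi)$, because $|a_x-b_x|\ge1/K$. Prescribed values at $m$ or more sites have probability at most $(1-1/K)^m$. Now apply Warren's theorem.
\end{proof}

On the lattice a solution may vanish on a half space. The next lemma shows that an $\ell^2$-solution with two sources is unlikely to do so, even approximately.

\begin{lem}\label{l:steep}
Let $Y$ consist of at most two sites outside $Q_{r^{5/4}}$, and let $\nu\in\RR^d$, $|\nu|_\infty\ge r^2$. The probability that there is $v\in\ell^2(\ZZ^d)$ with $\supp(H-z)v\subset Y$, $|v(0)|=1$ and
\begin{equation}\label{e:steep}
|v(x)|\le\exp(\nu\cdot x+|\nu|_\infty)\quad\text{for all }x\in Q_{r^{5/4}}
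\end{equation}
is at most $\exp(-r^{2/3})$.
\end{lem}

\begin{proof}
By symmetry we may assume $\nu_1=|\nu|_\infty$. Put
\[
\tau=e^{-\nu_1}\le e^{-r^2},\qquad t(x)=\lceil\nu\cdot x/\nu_1\rceil,\qquad x'=(x_2,\dots,x_d).
\]
The level sets of $t$ are called layers. We have $t(x+e_1)=t(x)+1$, and $t$ changes by at most one along any edge. By \eqref{e:steep}, $|v(x)|\le\tau^{-t(x)-1}$.
Let
\[
J=2d,\qquad p_0=1,\qquad p_{j+1}=2p_j+2J+11,\qquad b=p_J+2.
\]
All sites considered in Step 1 lie in $Q_{Cr}\subset Q_{r^{5/4}}$.

\emph{Step 1: on a thin slab, $v$ is described by few parameters.}
For $0\le j\le J$ let
\[
S_j=\{x:\ -b\le t(x)\le j,\ |x'|_\infty\le(j+1)r,\ |v(x)|\ge\tau^{p_j}\}.
\]
Start at $0$ and apply \eqref{e:cone} repeatedly with $e=-e_1$. Each step decreases $x_1$ and does not increase $t$. We find $r$ distinct sites with $t\le0$, $|x'|_\infty\le r$ and $|v|\ge C^{-r}\ge\tau$. They have $t\ge-2$ by \eqref{e:steep}, so $\sharp S_0\ge r$.
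Since $\sharp S_J\le Cr^{d-1}$, there is $j<J$ with $\sharp S_{j+1}\le r^{1/2}\sharp S_j$.

Some layer $\{t=i\}$, with $-p_j-1\le i\le j$, contains $m\ge c\,\sharp S_j\ge cr$ points of $S_j$.
Choose an integer $\rho$ with $(j+1)r\le\rho<(j+2)r$ such that $P=S_{j+1}\cap\{|x'|_\infty=\rho+1\}$ has
\[
k:=\sharp P\le\sharp S_{j+1}/r\le Cmr^{-1/2}.
\]
For given $m$ there are at most $\exp(Cmr^{-1/2}\log r)$ choices of $(j,i,\rho,P)$. We fix these data and estimate the probability that they occur.

Let $Z=\{-b\le t(x)\le i+1,\ |x'|_\infty\le\rho+1\}$. For $\xi\in\CC^P$ define $u_\xi$ on $Z$ as follows. It equals $\xi$ on $P\cap Z$. It vanishes at the other points with $|x'|_\infty=\rho+1$ or $t(x)\le-b+1$. At each remaining point $y$ it is determined by the equation $((H-z)u_\xi)(y-e_1)=0$.
This is a recursion in $y_1$ with at most $Cr$ steps, and $u_\xi(y)$ depends only on the $V_x$ with $t(x)<t(y)$.
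At the points where $u_\xi$ was set to zero we have $|v|\le\tau^{p_{j+1}}$. Hence for $\xi=v|_P$,
\begin{equation}\label{e:model}
|v-u_\xi|\le e^{Cr}\tau^{p_{j+1}}\le\tau^{p_{j+1}-1}\quad\text{on }Z.
\end{equation}

Let $U_0$ and $U_1$ be the parts of the layers $i$ and $i+1$ with $|x'|_\infty\le\rho$, and let $U=U_0\cup U_1$. We condition on the potential outside $U$. Then $\xi\mapsto u_\xi$ is non-random on $Z\setminus U_1$, and on $U_1$ it depends only on $V|_{U_0}$.

\emph{Step 2: test functions.}
Let $H_0$ be $H$ with the potential set to zero on $U$. To $q\in\ell^2(\ZZ^d)$ we associate the pair $\hat q=(q|_U,q^*)\in\CC^U\oplus\CC^U$, where $q^*=((H_0-z)q)|_U$.
Let $X$ be the space of pairs coming from functions with $\supp(H_0-z)q\subset U\cup Y$. Let $X_0\subset X$ come from those for which, in addition, $q$ and $(H_0-z)q$ vanish on $Y$.
Both spaces are non-random, and $X_0$ has codimension at most four in $X$.
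We have $\hat v\in X$ and $v^*=-Vv$ on $U$, so the Euclidean norm of $\hat v$ is at most $\tau^{-J-2}$. Since $H-z$ equals its transpose,
\begin{equation}\label{e:test}
\sum_{x\in U}v(x)\big(q^*(x)+V_xq(x)\big)=0\quad\text{for all }\hat q\in X_0.
\end{equation}

Put
\[
\gamma=\tau^{p_j+J+4},\qquad M=\lceil mr^{-1/4}\rceil,\qquad S'=\{x\in U_1:|u_\xi(x)|\ge\gamma\}.
\]
For $x\in U_1$ let $\lambda_x$ be the linear form $\hat q\mapsto q(x)$ on $X_0$.
Among the sets $F\subset S'$ with $\sharp F\le M$ choose, by a fixed rule, one which maximizes $\gamma^{-\sharp F}\vol(\lambda_x:x\in F)$. Here $\vol$ is the square root of the Gram determinant, and equals one for $F=\emptyset$.
By maximality, each $\lambda_x$, $x\in F$, has distance at least $\gamma$ from the span of the others. If $\sharp F<M$, then moreover each $\lambda_x$, $x\in S'$, is within $\gamma$ of the span of $\{\lambda_y:y\in F\}$.

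\emph{Step 3: if $\sharp F=M$, the potential on $F$ is overdetermined.}
Condition on $V|_{U_0}$. By Warren's theorem there are at most $r^{Ck}$ possibilities for $S'$. Fix one. This fixes $F$, and we condition on $V|_{U_1\setminus F}$ as well.
For $x\in F$ choose a unit vector $\hat q_x\in X_0$ with $q_x=0$ on $F\setminus\{x\}$ and $|q_x(x)|\ge\gamma$.
Insert it in \eqref{e:test} and replace $v$ by $u_\xi$ using \eqref{e:model}. We obtain
\[
|V_xg_x(\xi)-f_x(\xi)|\le\tau^{p_{j+1}-2}=\tau\gamma^2\qquad(x\in F),
\]
where $g_x(\xi)=u_\xi(x)q_x(x)$ and $f_x$ are linear forms which do not depend on $V|_F$. Since $|g_x(\xi)|\ge\gamma^2$, Lemma~\ref{l:count} bounds the probability of this case by $r^{Ck}e^{-M/K}$.

\emph{Step 4: if $\sharp F<M$, the potential on $U_0$ is overdetermined.}
There are at most $r^{CM}$ possibilities for $F$. Fix one, and let $X_F=\{\hat q\in X_0:q|_F=0\}$.
Let $\bar F$ be the set of $x\in U_1$ such that $\lambda_x$ has norm at most $\gamma$ on $X_F$. It depends only on $F$, and it contains $S'$.
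Let $\hat\zeta=(\zeta,\zeta^*)$ be the orthogonal projection of $\hat v$ onto $X\ominus X_F$, a space of dimension at most $M+4$. Then
\[
|v-\zeta|\le\gamma\tau^{-J-2}=\tau^{p_j+2}\ \text{ on }\bar F,\qquad
|v|\le2\gamma\le\tau^{p_j+2}\ \text{ on }U_1\setminus\bar F.
\]
Together with \eqref{e:model} this shows that on all of $Z$ the function $v$ is within $\tau^{p_j+2}$ of a non-random linear function of $(\xi,\hat\zeta)$.
The equation $V_xv(x)=zv(x)+\sum_{y\sim x}v(y)$ on $U_0$ therefore gives
\[
|V_xu_\xi(x)-f_x(\xi,\hat\zeta)|\le C\tau^{p_j+2}\qquad(x\in U_0)
\]
with non-random linear forms $f_x$. At least $m$ sites of $U_0$ have $|u_\xi|\ge\tau^{p_j}/2$. By Lemma~\ref{l:count} this case has probability at most $r^{C(M+k)}e^{-m/K}$.

Summing over both cases and over $(j,i,\rho,P)$ we get at most $\exp(-cmr^{-1/4})$ for each $m$. The sum over $m\ge cr$ is at most $\exp(-r^{2/3})$.
\end{proof}

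We deduce that $v$ is not uniformly small on any cube of radius $R$ away from its sources.

\begin{lem}\label{l:islands}
With probability at least $1-\frac12e^{-\sqrt r}$ the following holds. Let $Y\subset Q_{\ell+1}$, $\sharp Y\le2$, and let $v\in\ell^2(\ZZ^d)$ satisfy $\supp(H-z)v\subset Y$ and $\max_{Q_{2\ell}}|v|=1$. Then
\[
\max_{Q_R(w)}|v|\ge e^{-g}\quad\text{for all }w\in Q_\ell\text{ with }\dist(w,Y)>\ell^{4/5}.
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:steep}, with the origin moved to $x_*$ and with $\nu=2(x_*-w)$, for all $Y$, all $w\in Q_{4\ell}$ and all $x_*\in Q_{\ell^2}$ such that $|x_*-w|_\infty>R$ and $\dist(x_*,Y)>r^{5/4}$. These are at most $r^C$ events. With the stated probability none occurs, and we assume this.

Note that $\|v\|_\infty\le\|(H-z)v\|_2/\im z\le Ce^{\ell^3}$. Put
\[
M(w)=\max_x|v(x)|\,e^{-|x-w|_2^2},
\]
and call $w\in Q_{4\ell}$ free if $\dist(w,Y)>\ell^{4/5}$.

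We claim that if $w$ is free and $M(w)\ge e^{-g}$, then every maximizer $x_*$ lies in $Q_R(w)$.
The bound on $\|v\|_\infty$ gives $x_*\in Q_{\ell^2}$.
If $\dist(x_*,Y)\le r^{5/4}$, then $|v(x_*)|\le1$ and $M(w)\le\exp(-(\ell^{4/5}-r^{5/4})^2)<e^{-g}$, which is false.
Finally, maximality gives
\[
|v(x_*+x)|\le|v(x_*)|\exp\big(2(x_*-w)\cdot x+|x|_2^2\big).
\]
If $|x_*-w|_\infty>R=r^3$, this implies \eqref{e:steep} for $v(x_*+\cdot)/v(x_*)$, which was excluded. The claim follows. It implies $M(w')\ge e^{-2R-1}M(w)$ for all $w'\sim w$.

Let $x_0\in Q_{2\ell}$ with $|v(x_0)|=1$. For $e\in\{\pm e_1,\pm e_2\}$ consider the cone of sites $y$ with $2(y-x_0)\cdot e>|y-x_0|_1$. These four cones are disjoint, so one of them misses $Y$.
Iterating \eqref{e:cone} in that direction uses the equation only inside that cone. It leads to a site $w_0$ with $3\ell\le|w_0|_\infty\le3\ell+1$ and $M(w_0)\ge|v(w_0)|\ge e^{-C\ell}$.

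Now let $w\in Q_\ell$ be free. A cube which does not contain $w$ meets at most one of the four rays from $w$ in the directions $\pm e_1,\pm e_2$. So one of these rays leads through free sites to $Q_{4\ell}\setminus Q_{2\ell}$, all of whose sites are free. Hence $w_0$ is joined to $w$ by a path of at most $C\ell$ free sites.
By induction along the path, $M\ge e^{-C\ell R}\ge e^{-g}$ at each of them. The claim, applied at $w$, finishes the proof.
\end{proof}

The last ingredient says that no solution drops sharply across many edges.

\begin{lem}\label{l:drops}
Fix $Y\subset Q_{\ell+1}$ with $\sharp Y\le2$, an integer $1\le j\le dR$ and a unit lattice vector $e$. With probability at least $1-e^{-\ell}$, every $u$ with $(H-z)u=0$ on $Q_{2\ell-1}\setminus Y$ and $\max_{Q_{2\ell}}|u|\le1$ satisfies
\[
\sharp\big\{x\in Q_{2\ell-1}:\ |u(x)|\ge e^{-jg},\ |u(x+e)|\le e^{-(j+1)g}\big\}\le C\ell^d/\sqrt s .
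\]
\end{lem}

\begin{proof}
We may assume $e=e_1$. Write $Q=Q_{2\ell-1}$, $\alpha=e^{-jg}$, $\beta=\alpha e^{-g}$, and call the sites to be counted drops.
Let $\xi\in\CC^k$, $k\le C\ell^{d-1}$, list the values of $u$ on $Q_{2\ell}\setminus(Q+e_1)$ and of $(H-z)u$ on $Y$. Then $|\xi|_2^2\le Ck$.
Solving the equation recursively in $x_1$ gives $u(x)=\phi_x(\xi)$ for $x\in Q_{2\ell}$, with random linear forms $\phi_x$ of norm at most $e^{C\ell}$.
Put $t(x)=x_1-x_2$. By induction, $\phi_y$ depends only on the $V_x$ with $t(x)<t(y)$. Moreover, for $x\in Q$,
\begin{equation}\label{e:diagonal}
\phi_{x+e_1}+\phi_{x-e_2}=V_x\phi_x+\psi_x,
\end{equation}
where $\psi_x$ depends only on the $V_y$ with $t(y)<t(x)$.

Cut the lines of direction $e_1+e_2$ in $Q$ into segments of at most $s$ sites, $n$ segments in all, with $\ell^d/s\le n\le C\ell^d/s$.
Enumerate them by increasing $t$, and along each line by increasing $x_1$. Let $\cF_i$ be generated by the potential on the first $i$ segments.
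If $x$ lies in segment $i$, then $\phi_x$ is $\cF_{i-1}$-measurable. Iterating \eqref{e:diagonal} along the line gives
\begin{equation}\label{e:linear}
\phi_{x+e_1}=\sum_{y}\pm V_y\phi_y+(\text{an $\cF_{i-1}$-measurable form}),
\end{equation}
where $y$ runs through the sites of segment $i$ up to and including $x$.

Fix $F\subset Q$. Let $F_{<i}$ be its part in the first $i-1$ segments. Define the $\cF_{i-1}$-measurable quadratic form
\[
q_i(\xi)=|\xi|_2^2+\beta^{-2}\sum_{x\in F_{<i}}|\phi_{x+e_1}(\xi)|^2,
\]
and let $\|\cdot\|_i$ be the dual norm on linear forms. Call a site $x$ of segment $i$ \emph{active} if $\|\phi_x\|_i\ge\alpha e^{-g/4}$. Call it \emph{silent} if it is active and $\|\phi_{x+e_1}\|_i\le\alpha e^{-g/2}$.

Given $\cF_{i-1}$, there is $\xi_i$ with $q_i(\xi_i)=1$ and $|\phi_x(\xi_i)|^2\ge\|\phi_x\|_i^2/(2ks)$ for all $x$ in segment $i$. Indeed, a uniformly random point of the unit sphere violates each of these inequalities with probability at most $1/(2s)$.
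Evaluate \eqref{e:linear} at $\xi_i$ and apply the Kolmogorov--Rogozin inequality to the real or the imaginary part. It follows that the $m$-th active site of the segment is silent with conditional probability at most $C/\sqrt m$.
So the conditional expectation of the number of silent sites in the segment is at most $C\sqrt s$. By the Azuma--Hoeffding inequality,
\[
\PP\big(\text{more than }Cn\sqrt s\text{ sites are silent}\big)\le e^{-n/s}\le\exp(-s\ell^{d-1}).
\]
There are at most $\exp(CR\ell^{d-1}\log\ell)$ sets $F$ with $\sharp F\le(2j+3)k$. Hence, with probability at least $1-e^{-\ell}$, each of them has at most $Cn\sqrt s$ silent sites.

Now let $u$ be given, with parameter $\xi$. We build $F$ segment by segment. If segment $i$ contains a drop $x$ with $\|\phi_{x+e_1}\|_i>\alpha e^{-g/2}$, we add one such $x$ to $F$.
This multiplies the determinant of the quadratic form by $1+\beta^{-2}\|\phi_{x+e_1}\|_i^2\ge e^g$. The determinant starts at one and never exceeds $e^{(2j+3)gk}$. Thus $\sharp F\le(2j+3)k$.
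Since $F$ consists of drops, $q_i(\xi)\le Ck+\sharp F\le e^{g/2}$ for all $i$, and so every drop is active. Therefore every drop is silent or lies in a segment which meets $F$. The number of drops is at most $Cn\sqrt s+s\,\sharp F\le C\ell^d/\sqrt s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:regular}]
We treat the site $0$. With probability at least $1-e^{-\sqrt r}$, the conclusion of Lemma~\ref{l:islands} holds together with that of Lemma~\ref{l:drops} for all $Y$, $j$ and $e$.
Let $v$ be as in Definition~\ref{d:regular}, with sources in $Y$ and normalized by $\max_{Q_{2\ell}}|v|=1$.
Suppose $x\in Q_\ell$, $\dist(x,Y)>\ell^{4/5}$ and $|v(x)|<e^{-\ell^2}$.
There is a path $x^{(0)},\dots,x^{(m)}=x$ in $Q_R(x)$ with $m\le dR$ and $|v(x^{(0)})|\ge e^{-g}$.
Since $(dR+1)g\le\ell^2$, there is a first $j\ge1$ with $|v(x^{(j)})|<e^{-(j+1)g}$. Then $x^{(j-1)}$ is one of the sites counted in Lemma~\ref{l:drops}. So the number of $x\in Q_\ell$ with $|v(x)|<e^{-\ell^2}$ is at most
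\[
C\ell^{4d/5}+CR^{d+1}\ell^d/\sqrt s\le C\ell^d/R\le\sharp Q_\ell/r .\qedhere
\]
\end{proof}

\section{Resampling at the foot of a resonance}\label{s:resonances}

In this section we prove Theorem~\ref{t:main}. We may assume $|E|\le K+2d+1$, since otherwise $I$ misses the spectrum. Put
\[
N=\lfloor r^{1/5}\rfloor,\qquad L=\lfloor\exp(r^{1/20})\rfloor,\qquad z_j=E+ie^{-j\ell^2}\quad(0\le j\le N),
\]
and $G_j=(H-z_j)^{-1}$. We measure resonances by
\[
\Gamma(x)=\max\Big\{1,\max_{0\le j\le N}|G_j(x,x)|\Big\},\qquad
h(w)=\ell^{-2}\log\max_{x\in Q_\ell(w)}\Gamma(x),
\]
and call $h(w)$ the \emph{height} at $w$.

Using all the $z_j$ lets the diagonal of the Green function control its other entries. For $t$ in the spectrum of $H$ we have
\[
|t-z_j|^{-1}\le|t-z_N|^{-1}\le Ce^{\ell^2}\sum_{m=0}^N\im(t-z_m)^{-1},
\]
as one sees by keeping the term for which $\im z_m$ is the smallest value not below $\min\{1,|t-E|\}$. By the spectral theorem and the Cauchy--Schwarz inequality, every configuration therefore satisfies
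\begin{equation}\label{e:offdiagonal}
|G_j(x,y)|^2\le e^{4\ell^2}\,\Gamma(x)\Gamma(y)\qquad(x,y\in\ZZ^d,\ 0\le j\le N).
\end{equation}

Let $\PP_w$ denote conditional probability given the potential outside $Q_\ell(w)$.

\begin{dfn}
A site $w$ is \emph{regular} if it is $z_j$-regular for all $0\le j\le N$. It is \emph{stable} if $\PP_w(w\text{ is not regular})\le r^{-1/2}$.
\end{dfn}

Stability depends only on the potential outside $Q_\ell(w)$. By Theorem~\ref{t:regular} and Markov's inequality,
\begin{equation}\label{e:good}
\PP(w\text{ is regular and stable})\ge1-e^{-\sqrt r/2}.
\end{equation}

\begin{lem}\label{l:height}
(a) If $w$ is regular and $w'\sim w$, then $h(w')\le h(w)+6$.

(b) If two configurations agree outside $Q_\ell(w)$, their heights $h$ and $h'$ satisfy
\[
h'(w')\le h(w')+h(w)+h'(w)+7\quad\text{for all }w'\in\ZZ^d.
\]

(c) If $w$ is stable, then $\PP_w(h(w)>9)\le r^{-1/4}$.
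\end{lem}

\begin{proof}
Write $B=Q_\ell(w)$.

(a) Let $x_0$ maximize $\Gamma$ on $Q_{\ell+1}(w)$. We show that
\begin{equation}\label{e:half}
\Gamma(x)\ge e^{-6\ell^2}\Gamma(x_0)\quad\text{for at least half of the sites }x\in B,
\end{equation}
which implies (a). This is trivial if $\Gamma(x_0)=1$. Otherwise $\Gamma(x_0)=|G_j(x_0,x_0)|$ for some $j$. Regularity, applied to $v=G_j\delta_{x_0}$, gives $|G_j(x,x_0)|\ge e^{-\ell^2}\Gamma(x_0)$ for at least half of the $x\in B$. Now use \eqref{e:offdiagonal}.

(b) The difference $W=V'-V$ is supported in $B$, and
\[
G_j'=G_j-G_jWG_j+G_jWG_j'WG_j .
\]
Applying \eqref{e:offdiagonal} to both configurations we find
$\Gamma'(x)\le e^{7\ell^2}\,\Gamma(x)\max_B\Gamma\,\max_B\Gamma'$ for every $x$.

(c) We use a decoupling by the Cauchy--Schwarz inequality, in the spirit of \cite{CTV}. Fix $j$ and write $z=z_j$, $G=G_j$. Superscripts indicate flipped sites, and $\Delta_x$ is the change of $V_x$ under a flip. For $y\in B$ let
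\[
Z_y=\big\{x\in B\setminus\{y\}:\ |G^{xy}(x,x)|\ge e^{3\ell^2}\big\}.
\]
We claim that if $w$ is regular for the unflipped configuration, then
\begin{equation}\label{e:pairs}
\sharp(Z_y\cap Z_{y'})\le2\,\sharp B/r\qquad(y\ne y').
\end{equation}

Since $1/G^{xy}(x,x)=1/G^y(x,x)+\Delta_x$, every $x\in Z_y$ satisfies $|G^y(x,x)+1/\Delta_x|\le Ce^{-3\ell^2}$. Hence
\begin{equation}\label{e:close}
|G^{y'}(x,x)-G^{y}(x,x)|\le Ce^{-3\ell^2}\qquad(x\in Z_y\cap Z_{y'}).
\end{equation}
As $G$ equals its transpose, the rank one formula reads $G^y=G-u_yu_y^{\mathsf T}$, where $u_y$ is a complex multiple of $G\delta_y$. With $v_\pm=u_y\pm u_{y'}$ we get
\[
G^{y'}-G^y=\tfrac12\big(v_+v_-^{\mathsf T}+v_-v_+^{\mathsf T}\big).
\]
The $(y,y)$ entry of $(H^y-z)(G^{y'}-G^y)(H^{y'}-z)=H^y-H^{y'}$ is $\Delta_y$. It involves only the values of $v_\pm$ at $y$ and its neighbours. Therefore
\[
\max_{Q_{2\ell}(w)}|v_+|\cdot\max_{Q_{2\ell}(w)}|v_-|\ge c.
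\]
Both $(H-z)v_\pm$ are supported in $\{y,y'\}$. By regularity, $|v_+(x)v_-(x)|\ge ce^{-2\ell^2}$ for all but $2\,\sharp B/r$ sites of $B$. The left side of \eqref{e:close} equals $|v_+(x)v_-(x)|$, so \eqref{e:pairs} follows.

From \eqref{e:pairs} we obtain
\[
\Big(\sum_{y\in B}\sharp Z_y\Big)^2\le\sharp B\sum_{y,y'\in B}\sharp(Z_y\cap Z_{y'})\le\frac{3(\sharp B)^4}{r}.
\]
Since $w$ is stable, the $\PP_w$-expectation of $\sum_y\sharp Z_y$ is at most $3(\sharp B)^2r^{-1/2}$. Flipping two sites changes probabilities by a factor of at most $K^2$. Thus
\[
\sum_{x\in B}\PP_w\big(|G_j(x,x)|\ge e^{3\ell^2}\big)\le Cr^{-1/2}\,\sharp B .
\]
If $w$ is regular and $h(w)>9$, then by \eqref{e:half} at least half of the sites of $B$ have $\Gamma\ge e^{3\ell^2}$. Summing over $j$ and using Markov's inequality we get
\[
\PP_w(h(w)>9)\le r^{-1/2}+C(N+1)r^{-1/2}\le r^{-1/4}.\qedhere
\]
\end{proof}

The bound in (c) is only a power of $r$. The next lemma collects this gain many times along the slope of a hill. The difficulty is that the slope may be located anywhere on a path of length $L$, which is far too long for a union bound.

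\begin{lem}\label{l:hill}
For every nearest neighbour path $w_0,\dots,w_n$ with $n\le dL$,
\[
\PP\Big(h(w_0)\ge N-1,\ \min_{k\le n}h(w_k)\le9\Big)\le\tfrac14L^{-d}.
\]
\end{lem}

\begin{proof}
Write $h_k=h(w_k)$ and $\cA_t=\{h_0\ge t,\ \min_kh_k\le9\}$. Let $\cG$ be the event that all $w_k$ are regular and stable. Put $\theta=r^{-1/4}$, $m=\log_2(dL)$ and $D=31+25m$. We claim that for $t>9$,
\begin{equation}\label{e:step}
\PP(\cA_t)\le8\theta(m+1)^2\,\PP(\cA_{t-D})+\PP(\cG^c).
\end{equation}

On $\cA_t\cap\cG$ let $k_*\ge1$ be the first index with $h_{k_*}\le9$. Put
\[
\sigma_i=15+25i,\qquad n_i=\sharp\{k<k_*:h_k\le\sigma_i\}.
\]
By Lemma~\ref{l:height}(a), $h_{k_*-1}\le15$, so $1\le n_0\le n_1\le\dots\le dL$. Hence there is a first $i\le m$ with $n_{i+1}\le2n_i$. Define $p\le m$ by $2^p\le n_i<2^{p+1}$.
There are at most $(m+1)^2$ pairs $(i,p)$. Fix one, and let $\cT\subset\cA_t\cap\cG$ be the event that it occurs. The events
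\[
\cT_k=\cT\cap\{k<k_*,\ h_k\le\sigma_i\}
\]
satisfy $\sum_k\PP(\cT_k)\ge2^p\,\PP(\cT)$.

Let $\widehat\cT_k$ be the set of configurations which agree outside $Q_\ell(w_k)$ with some element of $\cT_k$. We call such an element a witness. Put $\cD_k=\widehat\cT_k\cap\{h_k\le9\}$.
The event $\widehat\cT_k$ depends only on the potential outside $Q_\ell(w_k)$, and $w_k$ is stable on it. On $\cT_k$ we have $h_k>9$. So Lemma~\ref{l:height}(c) gives
\[
\PP(\cT_k)\le\theta\,\PP(\widehat\cT_k)\le2\theta\,\PP(\cD_k).
\]

Let $\omega'\in\cD_k$ have the witness $\omega$. Then $h_k(\omega')\le9$ and $h_k(\omega)\le\sigma_i$. By Lemma~\ref{l:height}(b),
\begin{equation}\label{e:witness}
h_{k'}(\omega)\le h_{k'}(\omega')+\sigma_i+16\quad\text{for all }k'.
\end{equation}
Taking $k'=0$ we see that $\cD_k\subset\cA_{t-D}$.

Next we show that a configuration $\omega'$ lies in at most $2^{p+2}$ of the sets $\cD_k$. Let $k$ be the largest index with $\omega'\in\cD_k$, and let $\omega$ be a witness for this index.
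If $\omega'\in\cD_{k'}$, then $k'\le k<k_*(\omega)$, and \eqref{e:witness} gives $h_{k'}(\omega)\le\sigma_i+25=\sigma_{i+1}$. So the number of such $k'$ is at most $n_{i+1}(\omega)\le2^{p+2}$. Altogether
\[
\PP(\cT)\le2^{-p}\cdot2\theta\sum_k\PP(\cD_k)\le8\theta\,\PP(\cA_{t-D}),
\]
and summation over $(i,p)$ proves \eqref{e:step}.

Since $m\le Cr^{1/20}$, we have $8\theta(m+1)^2\le\frac12$. Starting from $t=N-1$ we can iterate \eqref{e:step} at least $cN/D\ge cr^{3/20}$ times. With \eqref{e:good} this yields
\[
\PP(\cA_{N-1})\le2^{-cr^{3/20}}+2(dL+1)e^{-\sqrt r/2}\le\tfrac14L^{-d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\eta=\im z_N=e^{-N\ell^2}$ and $\varphi(t)=\eta\im(t-z_N)^{-1}$. For finite $\Lambda$ put
\[
S_\Lambda=\Tr[\chi_\Lambda\varphi(H)]=\eta\sum_{x\in\Lambda}\im G_N(x,x),\qquad S'_\Lambda=\Tr\varphi(H^\Lambda).
\]
A perturbation of rank $k$ changes the resolvent at $z_N$ by an operator of rank at most $k$ and norm at most $2/\eta$. Hence
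\begin{equation}\label{e:rank}
|S_\Lambda-S'_\Lambda|\le4\,\sharp\partial\Lambda,
\end{equation}
and a flip changes $S'_\Lambda$ by at most $2$. By the Efron--Stein inequality, $S'_\Lambda$ has variance at most $2\,\sharp\Lambda$.

Suppose first that $\Lambda$ is non-empty and lies in a cube with $L^d$ sites, and fix $w\in\Lambda$.
By \eqref{e:good} and Lemma~\ref{l:height}(c), $\PP(h(w)>9)\le\frac14$.
If $S_\Lambda\ge1$, then $|G_N(x,x)|\ge\eta^{-1}L^{-d}$ for some $x\in\Lambda$, and so $h(x)\ge N-1$.
Applying Lemma~\ref{l:hill} to a shortest path from each $x\in\Lambda$ to $w$, we get $\PP(S_\Lambda\ge1)\le\frac12$.
By \eqref{e:rank} and Chebyshev's inequality, $\EE S'_\Lambda\le1+4\,\sharp\partial\Lambda+2(\sharp\Lambda)^{1/2}$.
For $d\ge2$ the isoperimetric inequality gives $(\sharp\Lambda)^{1/2}\le\sharp\partial\Lambda$. Thus
\[
\EE S_\Lambda\le C\,\sharp\partial\Lambda .
\]

Now let $\Lambda$ be any finite set. Some translate of the grid of cubes of side $L$ cuts at most $d\,\sharp\Lambda/L$ edges inside $\Lambda$. Since $S_\Lambda$ is additive in $\Lambda$, we obtain from this and \eqref{e:rank}
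\[
\EE S_\Lambda+\EE S'_\Lambda\le C\big(\sharp\Lambda/L+\sharp\partial\Lambda\big).
\]

It remains to choose $r$. We may assume that $\eps$ is small, since otherwise the theorem is trivial. By \eqref{e:parameters}, $|\log\eta|\le r^A$ with $A=36d+73$. Take $r=\lfloor|\log\eps|^{1/A}\rfloor$. Then $\eps\le\eta$, so $\chi_I\le2\varphi$. Since $20A<1500d$, we have $L\ge\exp(|\log\eps|^\kappa)$.
\end{proof}

\section{Application to the Anderson model}\label{s:random}

To pass to general distributions we write them as mixtures of two-point distributions. This is a variant of the Bernoulli decomposition of \cite{AGKW}.

\begin{proof}[Proof of Theorem~\ref{t:anderson}]
(a) The support of $\mu$ contains two points. Hence there are $\delta,q>0$ such that
\[
m(t):=\mu\{t':|t'-t|\ge\delta\}\ge q\quad\text{for all }t\in\RR.
\]
Let $(V_x,V_x')$, $x\in\ZZ^d$, be independent pairs with distribution
\[
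\chi_{\{|t-t'|\ge\delta\}}\,m(t)^{-1}\,\mu(dt)\,\mu(dt').
\]
Then $V_x$ has distribution $\mu$. Given that the unordered pair $\{V_x,V'_x\}$ is $\{t,t'\}$, we have $V_x=t$ with probability $m(t')/(m(t)+m(t'))\ge q/2$.
So, conditionally on all unordered pairs, $V$ satisfies Assumption~\ref{a:two} with a constant $K$ depending only on $\mu$.
Apply Theorem~\ref{t:main} and average over the pairs. By translation invariance,
\[
\EE\langle\delta_0,\chi_I(H)\delta_0\rangle\le C\Big(e^{-|\log\eps|^\kappa}+\frac{\sharp\partial\Lambda}{\sharp\Lambda}\Big)
\]
for every finite non-empty $\Lambda$. Letting $\Lambda$ run through a van Hove sequence proves (a).

(b) Couple the two potentials site by site so that their expected difference is at most $\eps^2$ in absolute value. At each site they then differ by more than $\eps$ with probability at most $\eps$.
In a cube $\Lambda$ the two operators therefore differ by an operator of norm at most $\eps$ plus an operator of expected rank at most $\eps\,\sharp\Lambda$.
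The min-max principle gives, in the infinite volume limit,
\[
N_\mu(E-\eps)-\eps\le N_{\mu'}(E)\le N_\mu(E+\eps)+\eps .
\]
The claim now follows from (a).
\end{proof}

\begin{thebibliography}{AGKW09}

\bibitem[AGKW09]{AGKW} M.~Aizenman, F.~Germinet, A.~Klein and S.~Warzel, \emph{On Bernoulli decompositions for random variables, concentration bounds, and spectral localization}, Probab. Theory Related Fields \textbf{143} (2009), 219--238.

\bibitem[BK05]{BKenig} J.~Bourgain and C.~E. Kenig, \emph{On localization in the continuous Anderson--Bernoulli model in higher dimension}, Invent. Math. \textbf{161} (2005), 389--426.

\bibitem[BK13]{BKlein} J.~Bourgain and A.~Klein, \emph{Bounds on the density of states for Schr\"odinger operators}, Invent. Math. \textbf{194} (2013), 41--72.

\bibitem[CKM87]{CKM} R.~Carmona, A.~Klein and F.~Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. \textbf{108} (1987), 41--66.

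\bibitem[CS83]{CS} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983), 207--218.

\bibitem[CTV06]{CTV} K.~Costello, T.~Tao and V.~Vu, \emph{Random symmetric matrices are almost surely nonsingular}, Duke Math. J. \textbf{135} (2006), 395--413.

\bibitem[DS20]{DS} J.~Ding and C.~K. Smart, \emph{Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice}, Invent. Math. \textbf{219} (2020), 467--506.

\bibitem[GK13]{GK} F.~Germinet and A.~Klein, \emph{A comprehensive proof of localization for continuous Anderson models with singular random potentials}, J. Eur. Math. Soc. \textbf{15} (2013), 53--143.

\bibitem[GLV10]{GLV} M.~J. Gruber, D.~H. Lenz and I.~Veseli\'c, \emph{$L^p$-approximation of the integrated density of states for Schr\"odinger operators with finite local complexity}, arXiv:1004.3471.

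\bibitem[GN26]{GN} S.~Ganguly and A.~Nachmias, \emph{Eigenfunctions of Bernoulli Schr\"odinger operators have almost full support}, arXiv:2612.35493.

\bibitem[HM18]{HM} P.~D. Hislop and C.~A. Marx, \emph{Dependence of the density of states on the probability distribution for discrete random Schr\"odinger operators}, arXiv:1804.02444.

\bibitem[Imb17]{Imbrie} J.~Z. Imbrie, \emph{Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder}, arXiv:1705.01916.

\bibitem[LLZ26]{LLZ} L.~Li, S.~Liu and L.~Zhang, \emph{Localization near the edge for the lattice Anderson--Bernoulli model on general dimension}, arXiv:2609.30209.

\bibitem[LMV08]{LMV} D.~Lenz, P.~M\"uller and I.~Veseli\'c, \emph{Uniform existence of the integrated density of states for models on $\ZZ^d$}, Positivity \textbf{12} (2008), 571--589.

\bibitem[LZ22]{LZ} L.~Li and L.~Zhang, \emph{Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle}, Duke Math. J. \textbf{171} (2022), 327--415.

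\bibitem[PR93]{PR} R.~Pollack and M.-F. Roy, \emph{On the number of cells defined by a set of polynomials}, C. R. Acad. Sci. Paris S\'er. I \textbf{316} (1993), 573--577.

\bibitem[Rog61]{Rogozin} B.~A. Rogozin, \emph{An estimate for concentration functions}, Theory Probab. Appl. \textbf{6} (1961), 94--97.

\bibitem[ST85]{ST} B.~Simon and M.~Taylor, \emph{Harmonic analysis on $SL(2,\RR)$ and smoothness of the density of states in the one-dimensional Anderson model}, Comm. Math. Phys. \textbf{101} (1985), 1--19.

\bibitem[War68]{Warren} H.~E. Warren, \emph{Lower bounds for approximation by nonlinear manifolds}, Trans. Amer. Math. Soc. \textbf{133} (1968), 167--178.

\bibitem[Weg81]{Wegner} F.~Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B \textbf{44} (1981), 9--15.

\end{thebibliography}

\end{document}
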